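\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}

\title{Flexible smooth closed surfaces in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed $C^\infty$ surfaces of every genus, embedded in $\R^3$, which admit nontrivial isometric deformations depending smoothly on a parameter. This disproves Euler's rigidity conjecture in the smooth category. In positive genus the surfaces are tight, so Alexandrov's rigidity theorem for analytic tight surfaces does not extend to smooth ones. Both results come from a non-uniqueness theorem for the Gauss--Codazzi equations on a negatively curved band of revolution.
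\end{abstract}
\maketitle

\section{Introduction}

This paper is about the extent to which the metric of a closed surface determines its embedding in $\R^3$. When the Gauss curvature $K$ is positive, the answer is given by the solution of the Weyl problem. An embedding exists by Nirenberg \cite{N1} and Pogorelov \cite{P}. It is unique up to congruence by the theorems of Cohn-Vossen, Herglotz and Pogorelov (see \cite{P}), and this makes the Brown--York mass well defined. For $K\ge0$, curvature estimates were obtained by Guan--Li \cite{GL} and Hong--Zuily \cite{HZ}. Guan--Lu \cite{GLu} extended them to hypersurfaces of nonnegative extrinsic scalar curvature in warped products and other ambient spaces; see Li--Wang \cite{LW} and Lu \cite{Lu} for the resulting existence theory. All of this depends on the sign of the extrinsic curvature.

Without a sign condition uniqueness fails, since a bump on a planar piece can be reflected. This example gives no continuous deformation. A conjecture going back to Euler in 1766 states that there is none: a closed surface cannot be bent without being stretched. For smooth surfaces the question appears in the problem lists of Yau \cite{Y} and Ghomi \cite{Gh}. The conjecture is false for polyhedra by Connelly \cite{Co}, and for $C^1$ surfaces by the Nash--Kuiper method \cite{Ku}. Closed surfaces of revolution with nontrivial \emph{infinitesimal} bendings were found by Cohn-Vossen \cite{CV}, and analytic ones by Trotsenko \cite{T}. To our knowledge, no closed surface of class $C^2$ was known to bend.

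\medskip

We use the following terms. Smooth means $C^\infty$. A closed surface in $\R^3$ is {\bf flexible} if its embedding lies in a continuous family of isometric embeddings which are not all congruent. It is {\bf tight} if $\int_{\{K>0\}}K\,dA=4\pi$, the least possible value. Our main result is the following.

\begin{theorem}\label{thm1}
For every genus there are a closed orientable surface $M$ of that genus, a smooth metric $g$ on $M$, and a smooth map $\R\times M\to\R^3$, $(\alpha,x)\mapsto X_\alpha(x)$, such that
\begin{enumerate}
\item each $X_\alpha$ is an isometric embedding of $(M,g)$;
\item the surfaces $X_\alpha(M)$, $0\le\alpha<\pi$, are pairwise non-congruent.
\end{enumerate}
If the genus is positive, these surfaces are tight.
\end{theorem}

Tight surfaces are the analogue of convex surfaces in higher genus. Alexandrov \cite{A} proved that analytic tight surfaces are determined by their metric. Nirenberg \cite{N2} proved this for smooth ones, assuming that $\nabla K\ne0$ where $K=0$ and a condition on closed asymptotic curves. Han--Khuri \cite{HK} allowed $K$ to change sign to finite order. Theorem \ref{thm1} gives a negative answer to the question whether all smooth tight surfaces are rigid \cite{Gh}.

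\medskip

The deformation takes place in a band whose metric is rotationally symmetric but whose shape is not.

\begin{theorem}\label{thm2}
There are a smooth embedded surface of revolution $X^0:\R\times\mathbb S^1\to\R^3$ about the $z$-axis and a band $A=(t_-,t_+)\times\mathbb S^1$ such that $K<0$ on $A$, and $X^0$ maps the two components of the complement of $A$ onto exteriors of discs in two horizontal planes. Moreover, there is a smooth embedding $X$ inducing the same metric as $X^0$ such that
\begin{enumerate}
\item on each component of the complement of $A$, $X$ equals $X^0$ followed by a rigid motion commuting with the rotations about the $z$-axis;
\item the second fundamental form of $X$ is not invariant under $\theta\mapsto\theta+\alpha$ unless $\alpha\in\pi\mathbb Z$.
\end{enumerate}
\end{theorem}

If $\mathcal R_\alpha$ is the rotation about the $z$-axis, then
\begin{equation}\label{flex}
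X_\alpha(t,\theta)=\mathcal R_{-\alpha}X(t,\theta+\alpha)
\end{equation}
is an isometric deformation which fixes every point outside $A$. So the surface can be closed up in any way.

To prove Theorem \ref{thm2} we need a solution of the Gauss--Codazzi equations which is not symmetric, but agrees with the symmetric one to infinite order on $\partial A$. Near $\partial A$ we concentrate the curvature on finite chains of thin rings. A chain traps infinitesimal bendings of prescribed high frequencies. The quadratic interaction of two trapped bendings produces a low frequency, and this is used to cancel the low frequencies arriving from the interior. What remains is exponentially small, and is cancelled by later chains.

Infinitesimal bendings created by a polygonal meridian are due to Cohn-Vossen \cite{CV}. Passing a solution to higher and higher frequencies is the principle behind the non-uniqueness examples of Pli\'s \cite{Pl} and Colombini--Jannelli--Spagnolo \cite{CJS} for linear equations. Quadratic interactions are used to steer Fourier modes by Agrachev--Sarychev \cite{AS}, and to drive low frequencies by high ones in Coiculescu--Palasek \cite{CP}. We use these ideas, but none of these results.

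\medskip

Section 2 contains the equations, a stability estimate and the analysis of a chain. Theorem \ref{thm2} is proved in Section 3. In Section 4 we deduce Theorem \ref{thm1} and state what remains open.

\section{Preliminary estimates}

Consider a surface of revolution $r=r(z)$ with $r_{zz}>0$. Its metric is $dt^2+r^2d\theta^2$, where $t$ is the arclength of the meridian. Put $d\sigma=r^{-2}dz$, denote $d/d\sigma$ by a prime, and set
\[
\eta=1/r,\qquad b=r^3r_{zz}>0,\qquad a=-\eta\eta',\qquad c=1+\eta'^2 .
\]
Then $\eta'=-r_z$ and
\begin{equation}\label{base}
\eta''=-b\eta,\qquad c'=2ab,\qquad a'=b\eta^2-\eta'^2 .
\end{equation}
Conversely, a positive function $b$ and initial values of $\eta,\eta'$ determine the meridian.

Write the second fundamental form of an isometric immersion as
\[\II=rl\,d\theta^2+2r^{-1}w\,d\theta\,dt+N\,dt^2.\]
The Gauss--Codazzi equations are
\[
l_t=r^{-2}w_\theta+r_tN,\qquad w_t=rN_\theta,\qquad lN=r^{-3}w^2-r_{tt}.
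\]
The surface of revolution itself has $w=0$ and $l=l_0:=c^{-1/2}$. Put $l=l_0(1+cy)$. We have $d\sigma=l_0r^{-2}dt$, $r_t=-l_0\eta'$ and $r^3r_{tt}=bl_0^4$. So the Gauss equation reads
\[
r^3N=l_0^3(-b+bcy+c^2F),\qquad F=\frac{w^2-by^2}{1+cy},
\]
and the Codazzi equations become
\begin{equation}\label{sys}
y'=w_\theta+aF,\qquad w'=by_\theta+cF_\theta .
\end{equation}
In the Riemann invariants $p_\pm=(1\pm cw/\sqrt b)/(1+cy)$, this system is
\begin{equation}\label{riem}
p_\pm'\pm\sqrt b\,p_\mp\,\partial_\theta p_\pm=\frac{c'}{2c}(p_+p_--1)p_\pm\pm\Big(\frac{c'}{c}-\frac{b'}{2b}\Big)\frac{p_+-p_-}{2}.
\end{equation}
We write $p=(p_+,p_-)$. The symmetric solution is $p=1$.

For a constant $s\ge1$ we may {\it rescale by $s$}. This means using $\tau=s(\sigma-\sigma_0)$ as the variable, and replacing $b,c,a,y,w$ by $s^{-2}b$, $s^{-2}c$, $s^{-1}a$, $s^2y$, $sw$. It leaves $p$ and (\ref{base})--(\ref{riem}) unchanged, with primes now denoting $d/d\tau$ and with $c=s^{-2}+\eta'^2$. The equations are also invariant under $\sigma\mapsto-\sigma$, $w\mapsto-w$.

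We call $(y,w)$, or $p$, {\it admissible} if it is real for real $\theta$ and $\pi$-periodic, with $y$ even and $w$ odd in $\theta$. Let $|\cdot|_\rho$ be the supremum norm for functions holomorphic in $|\mathrm{Im}\,\theta|<\rho$. For an interval $J$ put
\[L(J)=\int_J\Big(\frac{|b'|}{b}+\frac{|c'|}{c}\Big)d\sigma .\]
Both $L(J)$ and $\int_J\sqrt b\,d\sigma$ are invariant under rescaling. The letter $C$ denotes absolute constants.

\begin{lemma}\label{stab}
There is an absolute constant $C_0$ with the following property. Let $J$ be a compact interval with $\int_J\sqrt b\le1$, and let $0<\rho\le1$. Let $\tilde p$ be admissible and $C^1$ in $\sigma$, with $|\tilde p-1|_\rho\le\frac12$ and $|\partial_\theta\tilde p|_\rho\le1$. Suppose that $\tilde p$ solves (\ref{riem}) up to an error $E$ with $\int_J|E|_\rho\le\varepsilon$. Let admissible data be given at an endpoint of $J$, differing from $\tilde p$ by at most $\varepsilon$ in $|\cdot|_\rho$. If
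\[\varepsilon_1:=e^{C_0(1+L(J))}\varepsilon\le\rho,\]
then (\ref{riem}) has a smooth admissible solution $p$ on $J$ with these data, and $|p-\tilde p|_{\rho/4}\le\varepsilon_1$.
\end{lemma}

\begin{proof}
We may assume that the data are given at the left endpoint $\sigma=0$. Let $\mathcal Q_\pm(p)$ be the right side of (\ref{riem}). The equation for $q=p-\tilde p$ is
\begin{equation}\label{qeq}
q_\pm'\pm\sqrt b\,(\tilde p+q)_\mp\partial_\theta q_\pm=\mp\sqrt b\,q_\mp\partial_\theta\tilde p_\pm+\mathcal Q_\pm(\tilde p+q)-\mathcal Q_\pm(\tilde p)-E_\pm .
\end{equation}
For $|q|\le\frac12$ the right side is at most $\chi|q|+|E|$, where $\chi=\sqrt b+C(|b'|/b+|c'|/c)$. Define
\[\bar q(\sigma)=2\varepsilon\exp\int_0^\sigma\chi,\qquad \varrho'=-\sqrt b\,(\varrho+\bar q),\quad\varrho(0)=\rho .\]
For suitable $C_0$ we have $\bar q\le\varepsilon_1/10$, and hence $\varrho\ge\rho/e-\rho/10>\rho/4$.

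Consider the convex set of continuous $q$ on $\{|\mathrm{Im}\,\theta|<\varrho(\sigma)\}$, holomorphic in $\theta$, with $|q|\le\bar q$ and $\tilde p+q$ admissible. Since $|\mathrm{Im}\,\tilde p|\le|\mathrm{Im}\,\theta|$, the complex characteristics $\theta'=\pm\sqrt b(\tilde p+q)_\mp$ satisfy
\[|(\mathrm{Im}\,\theta)'|\le\sqrt b\,(|\mathrm{Im}\,\theta|+\bar q).\]
So they stay in the domain when followed back to $\sigma=0$. Integrating the right side of (\ref{qeq}) along them, starting from the data, defines a new function $\hat q$. It is holomorphic in $\theta$, has the same symmetries, and satisfies $|\hat q|\le2\varepsilon+\int_0^\sigma\chi\bar q=\bar q$.

The map $q\mapsto\hat q$ is continuous for locally uniform convergence. Its image is precompact, by Cauchy's estimates and the transport equation for $\hat q$. The Schauder--Tychonoff theorem gives a fixed point, which is smooth by the equation.
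\end{proof}

System (\ref{sys}) has a conserved quantity which controls the mean value $\bar y$ of $y$. The Gauss--Codazzi equations say that the connection of the frame $(\partial_t,r^{-1}\partial_\theta,\nu)$ is flat. Lift it to $SU(2)$, and let $\mathcal T$ be the trace of its holonomy along $0\le\theta\le\pi$. For a $\pi$-periodic solution, $\mathcal T$ is independent of $\sigma$. We call data, or a solution, {\it closed} if $\mathcal T=0$.

\begin{lemma}\label{mean}
There are absolute constants $\epsilon_1,\epsilon_2>0$ with the following property. Fix a parallel at which, after rescaling by $s$, we have $\frac12\le\eta\le1$ and $1\le c\le5$. Let $Z=(y-\bar y,w)$ satisfy $\sup|Z|\le\epsilon_1/s$. Then exactly one value $\bar y=\mathcal M(Z)\in[-\epsilon_2,\epsilon_2]$ makes the data closed. Moreover $\mathcal M(0)=0$, $\mathcal M$ is $Cs$-Lipschitz in the supremum norm, and it depends continuously on $\eta,\eta'$.
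\end{lemma}

\begin{proof}
Up to signs, the angular velocity of the frame along the parallel has components $(l,m,r_t)$, where $m=\II(\partial_t,\partial_\theta)$. In rescaled variables
\[l_0=(s\sqrt c)^{-1},\qquad l-l_0=\sqrt c\,y/s,\qquad m=\eta w/s.\]
Near $(l_0,0)$, the first two derivatives of $\mathcal T$ with respect to $(l,m)\in C^0$ are bounded by $C$. For constant $l$ and $m=0$ we have $\mathcal T=2\cos(\frac\pi2\sqrt{l^2+r_t^2})$, and $l_0^2+r_t^2=1$. So at $(l_0,0)$, $\mathcal T$ vanishes and its derivative with respect to the mean of $l$ is $-\pi l_0$. This derivative stays below $-l_0$ in a ball of radius $l_0/C$. The assertions follow.
\end{proof}

\medskip

We now define a chain, in rescaled variables. Let $\mu$ be a large even integer, and put
\[
d=\mu^{-2},\quad B=\mu^{-20},\quad\lambda=\mu^{60},\quad\delta=\mu^{-1000},\quad\ell=10\mu d .
\]
Fix a smooth function $\beta\ge0$ with support in $(0,1)$ and integral $1$, which first increases and then decreases. Put $\beta_j(\tau)=\delta^{-1}\beta((\tau-jd)/\delta)$. A {\it chain} is a function
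\begin{equation}\label{chain}
b=\delta+\sum_{j=1}^{10\mu-1}m_j\beta_j\qquad\text{on }[0,\ell],
\end{equation}
with masses $m_j>0$ as follows. For $1\le i\le3\mu/2$ put
\[k_i=2\lceil i/3\rceil,\qquad j_i=2\mu+4i-2 .\]
Thus each even $k\in[2,\mu]$ occurs three times among the $k_i$. Assign the frequency $i\lambda+k_i$ to the site $j_i-1$, and the frequency $i\lambda$ to the site $j_i+1$. These $3\mu$ frequencies are distinct and form a set $\mathcal K\subset[\lambda,2\mu\lambda]$. Their sites $j(\kappa)$ are called {\it light}, and carry masses close to $2/(\kappa^2d)$. All other sites are {\it heavy} and carry the mass $B$. No two light sites are adjacent, and $\int b\le C\mu^{-19}$.

Put $\varpi(\tau)=\exp\big(d^{-1}\mathrm{dist}(\tau,[2\mu d,8\mu d])\big)$, so that $\varpi(0)=\varpi(\ell)=e^{2\mu}$. For $y=Y\cos\omega\theta$ and $w=W\sin\omega\theta$, the linearization of (\ref{sys}) with a source $f$ is
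\begin{equation}\label{lin}
Y'=\omega W+f_1,\qquad W'=-\omega bY+f_2 .
\end{equation}
If $(Y_*,W_*)$ solves it with $f=0$, then
\begin{equation}\label{green}
(Y_*W-W_*Y)'=Y_*f_2-W_*f_1 .
\end{equation}

\begin{lemma}\label{modes}
For large $\mu$ there is a chain $b=b^0$, with $|\kappa^2d\,m_{j(\kappa)}-2|\le3\mu^{-98}$, which has the following properties.
\begin{enumerate}
\item For each $\kappa\in\mathcal K$, system (\ref{lin}) with $\omega=\kappa$ and $f=0$ has a solution $(y_\kappa,w_\kappa)$ with $y_\kappa(0)=y_\kappa(\ell)=0$ and $\varpi(|y_\kappa|+|w_\kappa|)\le\mu^C$. With $\epsilon_\kappa=(\kappa^2dB)^{-1}$,
\[
y_\kappa(jd)=\begin{cases}1&\text{if }j=j(\kappa),\\
-\epsilon_\kappa(1+O(\mu^{-37}))&\text{if }j=j(\kappa)\pm1,\\
O(\mu^{-37})&\text{at the other light sites},\\
O(\mu^{-37}\epsilon_\kappa)&\text{at the other heavy sites}.\end{cases}
\]
\item Let $\omega\in[\lambda/2,2\mu^3\lambda]$ be an integer and let $f$ be continuous. If $\omega=\kappa\in\mathcal K$, assume that $\int(y_\kappa f_2-w_\kappa f_1)=0$. Then (\ref{lin}) has a solution, linear in $f$, with $Y(0)=Y(\ell)=0$ and
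\[\sup\varpi(|Y|+|W|)\le\mu^C\sup\varpi|f| .\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take any masses $m_{j(\kappa)}=(2+\xi_\kappa)/(\kappa^2d)$ with $|\xi_\kappa|\le3\mu^{-98}$, and let $\omega$ be as in (2). Since $\omega^2\le4\mu^{126}$, Picard iteration shows that the transfer matrix for $(Y,\omega W)$ across $[jd,(j+1)d]$ is
\begin{equation}\label{transfer}
\begin{pmatrix}1&d\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\omega^2m_j&1\end{pmatrix}+O(\mu^{-700}),
\end{equation}
where $m_0=0$. So on this interval a solution is determined by $f$ and the values $Y_j=Y(jd)$ and $Y_{j+1}$. It is bounded by $\mu^C$ times their size. Continuity of $W$ at $jd$ is a linear equation of the form
\begin{equation}\label{row}
Y_{j-1}+Y_{j+1}+(\omega^2dm_j-2)Y_j=O(\mu^{-500})\max_{|i-j|\le1}|Y_i|+O(\mu^C)\sup_{|\tau-jd|\le d}|f| .
\end{equation}

At a heavy site, $\omega^2dm_j\ge\mu^{98}/4$. At a light site $j(\kappa)$ with $\kappa\ne\omega$ we have $|\omega/\kappa-1|\ge1/\kappa$, so $|\omega^2dm_j-2|\ge\mu^{-61}$. Let $\mathsf H$ and $\mathsf L$ be the maxima of $\varpi(jd)|Y_j|$ over the heavy and the light sites. Neighbouring weights differ by a factor at most $e$. So for $\omega\notin\mathcal K$,
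\begin{align*}
\mathsf H&\le C(\omega^2dB)^{-1}(\mathsf H+\mathsf L)+\mu^C\sup\varpi|f|,\\
\mathsf L&\le C\mu^{61}\mathsf H+\mu^C\sup\varpi|f| .
\end{align*}
As $\mu^{61}\mu^{-98}=\mu^{-37}$, these inequalities bound $\mathsf H$ and $\mathsf L$. The square system (\ref{row}) is therefore uniquely solvable, with the bound in (2).

For $\omega=\kappa\in\mathcal K$, omit equation $j(\kappa)$ and prescribe $Y_{j(\kappa)}$ instead. The same argument gives unique solvability. Take $f=0$ and $Y_{j(\kappa)}=1$. Then $\mathsf H\le C\epsilon_\kappa$, and the other light values are $O(\mu^{61}\epsilon_\kappa)=O(\mu^{-37})$. The heavy equations now give the remaining values in (1). The omitted equation is
\[\xi_\kappa=-Y_{j(\kappa)-1}-Y_{j(\kappa)+1}+O(\mu^{-500}).\]
Its right side is continuous in $\xi$ and at most $3\mu^{-98}$ in absolute value. By Brouwer's theorem, some $\xi$ solves these equations for all $\kappa$ at once. This defines $b^0$ and proves (1).

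Finally, for $\omega=\kappa$ and general $f$, prescribe $Y_{j(\kappa)}=0$. By (\ref{green}), the jump of $W$ at this site is $-\int(y_\kappa f_2-w_\kappa f_1)$, which vanishes by assumption.
\end{proof}

The next lemma shows that the two bendings trapped next to the site $j_i$ act nontrivially on the frequency $k_i$. Let $\eta$ solve $\eta''=-b^0\eta$ with $\frac23\le\eta(0)\le1$ and $\eta'(0)=-1$. Then $\frac12\le a\le2$ on $[0,\ell]$. For $k\le\mu$ let $\Psi_1,\Psi_2$ solve $\Psi''=-k^2b^0\Psi$, with initial values $(1,0)$ and $(0,1)$ at $\tau=0$. Since $k^2\int b^0\le C\mu^{-17}$,
\begin{equation}\label{psi}
\Psi_1=1+O(\mu^{-17}),\qquad\Psi_2=\tau+O(\mu^{-17}),\qquad|\Psi_1'|,|\Psi_2'|\le2 .
\end{equation}
For $k=k_i$, $\kappa_1=i\lambda+k$ and $\kappa_2=i\lambda$, define
\[
I_i(\Psi)=\int_0^\ell(k^2c\Psi+a\Psi')\,(w_{\kappa_1}w_{\kappa_2}-b^0y_{\kappa_1}y_{\kappa_2})\,d\tau
\]
and $v_i=(I_i(\Psi_1),I_i(\Psi_2))\in\R^2$.

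\begin{lemma}\label{resp}
We have
\[
v_i=-\frac{k(k^2-1)\,a(j_id)}{\kappa_2^5\,d^2}\Big[(1,\,j_id)+O(\mu^{-10})\Big].
\]
\end{lemma}

\begin{proof}
Write $b=b^0$, $y_1=y_{\kappa_1}$, $y_2=y_{\kappa_2}$, $\kappa=\kappa_2$, and let $\Psi$ be $\Psi_1$ or $\Psi_2$. We integrate by parts freely, since all boundary terms are $O(\mu^Ce^{-4\mu})$. Put
\[P=y_1y_2,\qquad D=y_1'y_2-y_1y_2',\qquad\Delta=\kappa_1^2-\kappa_2^2,\qquad\Xi=\kappa_1^2+\kappa_2^2 .\]
The equations for $y_1,y_2$ give
\[D'=-\Delta bP,\qquad 2y_1'y_2'=P''+\Xi bP,\qquad 2(y_1'y_2')'=-\Xi bP'+\Delta bD,\]
and therefore
\begin{equation}\label{third}
\Xi\,\big(2(bP)'-b'P\big)=\Delta bD-P''' .
\end{equation}

Let $G=k^2c\Psi+a\Psi'$. Since $w_{\kappa_1}w_{\kappa_2}=y_1'y_2'/(\kappa_1\kappa_2)$ and $\Xi-2\kappa_1\kappa_2=k^2$,
\[2\kappa_1\kappa_2I_i=\int G(P''+k^2bP)=\int(G''+k^2bG)P .\]
From (\ref{base}) we find $a''=b'\eta^2-4ab$ and
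\[G''+k^2bG=b'Q+4(k^2-1)ab\Psi',\qquad Q:=\eta^2\Psi'+k^2a\Psi .\]
Further,
\[Q'=(k^2-2)a\Psi'-k^2\eta'^2\Psi,\qquad Q''=-2(k^2-1)\eta'^2\Psi'+O(k^4b).\]
Multiplying (\ref{third}) by $Q$ and integrating gives
\[\int b'QP=-2\int Q'bP-\frac\Delta\Xi\int bQD+\frac1\Xi\int Q''P' .\]
The function $\Phi=4(k^2-1)a\Psi'-2Q'=2k^2(a\Psi'+\eta'^2\Psi)$ satisfies
\[\Phi'=2k^2b\,\big(\eta^2\Psi'-(k^2-2)a\Psi\big),\]
and $\int\Phi bP=\Delta^{-1}\int\Phi'D$. Hence
\[
2\kappa_1\kappa_2I_i=\int bD\Big[\frac{2k^2}{\Delta}\big(\eta^2\Psi'-(k^2-2)a\Psi\big)-\frac\Delta\Xi\big(\eta^2\Psi'+k^2a\Psi\big)\Big]+\frac1\Xi\int Q''P' .
\]
Both $2k^2/\Delta$ and $\Delta/\Xi$ equal $\frac k\kappa(1+O(\mu^{-59}))$. Since $(\eta'^2\Psi')'=O(k^2b)$, one more integration by parts in the last term gives
\begin{equation}\label{Iform}
2\kappa_1\kappa_2I_i=-\frac{2k(k^2-1)}{\kappa}\int bD\,\big(a\Psi+O(\mu^{-59})\big)+O\Big(\frac{k^4}{\kappa^2}\int b(|P|+|P'|)\Big).
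\end{equation}

It remains to insert Lemma \ref{modes}(1). As in (\ref{transfer}), the following statements hold up to errors $O(\mu^{-400})$. Between two bumps $y_1,y_2$ are affine. Across a bump they are constant, while $y_1',y_2'$ and $D$ move monotonically between their values on the two sides. In particular $|y_1'|+|y_2'|\le C/d$. Summing over the sites gives $\int b(|y_1|+|y_2|)\le C/(\kappa^2d)$. So the last term of (\ref{Iform}) is $O(k^4\kappa^{-4}d^{-2})$.

Between the bumps $j$ and $j+1$, up to the same errors,
\[d\cdot D=y_1((j+1)d)\,y_2(jd)-y_1(jd)\,y_2((j+1)d).\]
This is $\epsilon_\kappa(1+O(\mu^{-37}))$ for $j=j_i-1$ and $j=j_i$, and $O(\mu^{-37}\epsilon_\kappa)$ for all other $j$. The light masses are $O(\mu^{-98}B)$, and $a\Psi$ varies by $O(B)$ across a bump. So the first integral in (\ref{Iform}) equals
\[\frac{B\epsilon_\kappa}{d}\big((a\Psi)(j_id)+O(\mu^{-20})\big),\qquad\text{where}\quad\frac{B\epsilon_\kappa}{d}=\frac1{\kappa^2d^2}.\]
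The last term of (\ref{Iform}) has relative size $O(k/\kappa)$. The lemma follows from (\ref{psi}).
\end{proof}

The points $j_id$ are $4\mu^{-2}$ apart. Hence, for each even $k\in[2,\mu]$, any two of the three vectors $v_i$ with $k_i=k$ form a matrix whose inverse is bounded by $\mu^C$. By Cramer's rule there are numbers $x_i^0$ with
\begin{equation}\label{xzero}
\sum_{k_i=k}x_i^0v_i=0\quad\text{for each }k,\qquad\mu^{-C}\le|x_i^0|\le\mu^C .
\end{equation}

\section{Proof of Theorem \ref{thm2}}

Put $R=R(\mu)=\exp(-(\log\mu)^3)$, which is smaller than every fixed power of $1/\mu$ for large $\mu$. The main step is the following proposition. It says that small data, after a much smaller change, can be continued through a chain so as to become almost trivial.

\begin{prop}\label{absorb}
Let $\mu$ be large and $\rho_*=\mu^{-61}/16$. Rescale by $s\in[1,R^{-1/10}]$, and suppose that $\frac23\le\eta(0)\le1$, $\eta'(0)=-1$ and $b(0)=\delta$. Let $p^\circ$ be closed admissible data at $\tau=0$ with $|p^\circ-1|_{2/\sqrt\mu}\le R^{9/2}$. Then there are a chain $b$, whose masses differ from those of $b^0$ by at most $R^{0.9}$, and a closed admissible solution $p$ on $[0,\ell]$, such that
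\[
|p-1|_{\rho_*}\le R^{1/2},\qquad|p(\ell)-1|_{\rho_*}\le e^{-\mu},\qquad|p(0)-p^\circ|_{\rho_*}\le e^{-\mu^{2/5}} .
\]
\end{prop}

\begin{proof}
We first solve a Galerkin truncation of (\ref{sys}) by a fixed point argument, and then apply Lemma \ref{stab}. Put $\rho=\mu^{-1/2}$. Passing between $p$ and $(y,w)$ costs at most a factor $\mu^C$. So the Fourier coefficients of the data $(y^\circ,w^\circ)$ corresponding to $p^\circ$ are bounded by $R^4e^{-2\rho k}$.

\medskip\noindent
{\it Step 1: the unknowns.} We use functions of $\tau$ and of two angles $\theta,\vartheta$, in which $\vartheta=\lambda\theta$ will be substituted. Accordingly, $\partial_\theta$ in (\ref{sys}) acts as $\partial_\theta+\lambda\partial_\vartheta$. Expand $y$ and $F$ in the functions $\cos(k\theta+j\vartheta)$, and $w$ in the functions $\sin(k\theta+j\vartheta)$. Here $k$ is even, and either $j\ge1$ (a {\it high} mode), or $j=0$ and $k\ge0$ (a {\it low} mode). Put $\nu_{kj}=e^{\rho|k|+j/\mu}$. For a function $y$ with continuous coefficients $Y_{kj}(\tau)$, define
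\[
\|y\|=\sum_{k}\nu_{k0}\sup_\tau|Y_{k0}|+\sum_{j\ge1}\sum_k\nu_{kj}\sup_\tau\varpi|Y_{kj}|,
\]
and likewise for sine series. This norm is submultiplicative.

Let $\mathcal S$ be the finite set of modes with $\nu_{kj}\le e^{\mu^2}$. On $\mathcal S$ we have $|k|\le\mu^{5/2}$ and $j\le\mu^3$. So we may label its modes by $\omega=k+j\lambda$, and its high modes lie in $[\lambda/2,2\mu^3\lambda]$. It contains $\mathcal K$. Put $U_\kappa=(y_\kappa\cos\kappa\theta,\,w_\kappa\sin\kappa\theta)$, regarded in this way as a function of two angles.

The unknowns are a pair $V$ of functions with modes in $\mathcal S$, numbers $u_j$ indexed by the light sites, and numbers $x_i$. They range over the convex set
\begin{equation}\label{ball}
\|V\|\le R^{1.8},\quad|u_j|\le R^{0.9},\quad|x_i-x_i^0|\le R^{1/2},\quad x_i=x_i^0\ \text{ if }3\mid i .
\end{equation}
Set
\[
b=b^0+\sum u_j\beta_j,\qquad U=(y,w)=RU_*+V,\qquad U_*=(y_*,w_*)=\sum_{\kappa\in\mathcal K}A_\kappa U_\kappa,
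\]
where $A_{i\lambda}=1$ and $A_{i\lambda+k_i}=x_ie^{-\rho k_i}$. Then $\mu^{-C}\le\nu_\kappa|A_\kappa|\le\mu^C$ and $\|U_*\|\le\mu^C$. The functions $b,a,c$ differ from those for $b^0$ by $O(\mu^CR^{0.9})$. Hence
\begin{equation}\label{Fexp}
\|F\|\le\mu^CR^2,\qquad\|F-R^2(w_*^2-b^0y_*^2)\|\le\mu^CR^{2.8}.
\end{equation}
Let $Y_\omega$ and $F_\omega$ be the coefficients of $y$ and $F$. The projection of (\ref{sys}) to $\mathcal S$ says that each mode of $V$ solves (\ref{lin}), with coefficient $b^0$ and source
\[f_1=aF_\omega,\qquad f_2=-\omega cF_\omega-\omega(b-b^0)Y_\omega .\]
These sources have total norm at most $\mu^CR^{1.9}$.

\medskip\noindent
{\it Step 2: the fixed point.} We define a map $(V,u,x)\mapsto(\hat V,\hat u,\hat x)$.

For $\kappa\in\mathcal K$ put $\Lambda_\kappa=\int(y_\kappa f_2-w_\kappa f_1)$, and subtract $\Lambda_\kappa\beta_{j(\kappa)}/\int\beta_{j(\kappa)}y_\kappa$ from $f_2$ in the mode $\kappa$. Lemma \ref{modes}(2) now applies to every high mode, and defines the high modes of $\hat V$.

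For a low mode $k>0$, solve (\ref{lin}) with $Y(\ell)=W(\ell)=0$. Since $k^2\int b^0\le1$, this loses at most a factor $\mu^C$. For $k=0$, solve $Y'=f_1$ with $Y(\ell)=\mathcal M(Z)$, where $Z$ is the sum of the high modes of $U$ at $\tau=\ell$. We have $\sup|Z|\le\mu^CRe^{-2\mu}$, so Lemma \ref{mean} applies and gives $|Y(\ell)|\le\mu^CR^{0.9}e^{-2\mu}$. Altogether $\|\hat V\|\le\mu^CR^{1.9}\le R^{1.8}$.

Next let $\mathsf M_{\kappa j}=\int\beta_jy_\kappa^2$, where $j$ is a light site. By Lemma \ref{modes}(1), this $3\mu\times3\mu$ matrix differs from the identity by entries $O(\mu^{-74})$. By (\ref{ball}) and (\ref{Fexp}),
\[\frac{\Lambda_\kappa}{\kappa RA_\kappa}=-(\mathsf Mu)_\kappa+O(\mu^CR).\]
Define $\hat u$ by $(\mathsf M(\hat u-u))_\kappa=\Lambda_\kappa/(\kappa RA_\kappa)$. Then $|\hat u_j|\le\mu^CR\le R^{0.9}$.

Finally, for even $k\in[2,\mu]$ let $z_k=(kW(0),-Y(0))$, where $(Y,W)$ is the mode $k$ of $\hat V$. Let $z_k^\circ$ be the same vector for the data $(y^\circ,w^\circ)$. By (\ref{green}), the components of $z_k$ are
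\[\int(k^2c\Psi+a\Psi')F_k+k^2\int(b-b^0)\Psi Y_k,\qquad\Psi=\Psi_1,\Psi_2,\]
where $Y_k$ is a coefficient of the input $V$. Only products of modes with the same $j$ contribute to the low modes of $w_*^2-b^0y_*^2$. So its mode $k$ is
\[e^{-\rho k}\sum_{k_i=k}x_i\,(w_{i\lambda+k}\,w_{i\lambda}-b^0y_{i\lambda+k}\,y_{i\lambda}).\]
With (\ref{ball}) and (\ref{Fexp}), this gives
\[z_k=R^2e^{-\rho k}\Big(\sum_{k_i=k}x_iv_i+O(\mu^CR^{0.7})\Big).\]
Define $\hat x$ by $\hat x_i=x_i^0$ for $3\mid i$, and by
\[\sum_{k_i=k}(\hat x_i-x_i)v_i=R^{-2}e^{\rho k}(z_k^\circ-z_k).\]
By (\ref{xzero}) and the sentence preceding it, $|\hat x_i-x_i^0|\le\mu^CR^{0.7}\le R^{1/2}$.

The map is continuous and preserves the set (\ref{ball}). It is compact, because $\hat V$ has finitely many modes, bounded in $C^1[0,\ell]$. Take a fixed point, by Schauder's theorem. There all $\Lambda_\kappa$ vanish, so $U$ solves the projection of (\ref{sys}) to $\mathcal S$. Moreover $U(\ell)$ is closed, and $z_k=z_k^\circ$ for $2\le k\le\mu$.

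\medskip\noindent
{\it Step 3: the exact solution.} Substitute $\vartheta=\lambda\theta$. On the strip $|\mathrm{Im}\,\theta|<4\rho_*$, every mode satisfies $|e^{i\omega\theta}|\le\nu_{kj}^{1/4}$ and $|\omega|\le\mu^C\nu_{kj}^{1/4}$. Thus $U$ and $U_\theta$ are $O(\mu^CR)$ there. The error in (\ref{sys}) comes from the modes of $F$ outside $\mathcal S$, and is $O(\mu^Ce^{-\mu^2/2})$.

A chain has $\int\sqrt b\le\mu^{-1}$ and $L([0,\ell])\le C\mu\log\mu$. So Lemma \ref{stab}, applied from $\tau=\ell$ with the data $U(\ell)$, gives an exact closed solution $p$. The corresponding pair $(y,w)$ is within $e^{-\mu^2/4}$ of $U$ in $|\cdot|_{\rho_*}$. This proves the first estimate of the proposition. The second follows from the bounds for $Z$ and $\mathcal M(Z)$.

For the third, compare $U(0)$ with $(y^\circ,w^\circ)$ in $|\cdot|_{\rho_*}$. The modes $2\le k\le\mu$ agree. The remaining nonconstant modes of the data, and the low modes $k>\mu$ of $U(0)$, contribute at most $e^{-\sqrt\mu/2}$. The high modes of $U(0)$ contribute at most $e^{-2\mu}$. Both $p(0)$ and $p^\circ$ are closed and lie in the range of Lemma \ref{mean}. So their mean values differ by at most $Cse^{-\sqrt\mu/2}$. This gives the third estimate.
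\end{proof}

\medskip

We now attach chains alternately at the two ends of a piece of a hyperboloid. Between two chains we make the meridian much closer to horizontal. This compensates for the steepness of $b$ in a chain, and makes the limit surface smooth.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mu_0$ be a large even integer, and put
\[\mu_n=\mu_{n-1}^{200},\qquad R_n=R(\mu_n),\qquad\rho_n=\mu_n^{-62}.\]
On $J_0=[-\frac14,\frac14]$ take $b=1$ and $\eta=\cos\sigma$, which is the hyperboloid $r^2=1+z^2$. At $\sigma=0$ take the closed data $y=R_2^6\cos2\theta+\bar y$, $w=0$ given by Lemma \ref{mean}. Lemma \ref{stab}, with $\tilde p=1$, gives a closed solution $p^0$ on $J_0$ with $|p^0-1|_{1/4}\le CR_2^6$.

On either side of the waist we can use $r$ as a coordinate. Put $\psi=\log|r_z|$. Then
\begin{equation}\label{psir}
b=r^3e^{2\psi}\psi_r,\qquad c=1+e^{2\psi},\qquad\sqrt b\,|d\sigma|=\sqrt{\psi_r/r}\,|dr| .
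\end{equation}
So the meridian is determined by the positive function $\psi_r$. On an interval where $b$ is constant, $r_z^2+b/r^2$ is constant. If $b=\xi r_z^2$ at a point $r=r_0$ of such an interval, then
\[\psi_r=q_{\xi,r_0}(r):=\frac{\xi}{r^3\big(1+\xi(r_0^{-2}-r^{-2})\big)} .\]

\medskip\noindent
{\it Step 1: the induction.} For $n\ge1$ we add an interval $J_n^*$ to $J_{n-1}$, on the right if $n$ is odd and on the left if $n$ is even. We extend $b$ smoothly to $J_n=J_{n-1}\cup J_n^*$, and construct a closed admissible solution $p^n$ on $J_n$, with the following properties.
\begin{enumerate}
\item[(a)] $|p^n-p^{n-1}|_{2\rho_n}\le e^{-\mu_n^{1/3}}$ on $J_{n-1}$.
\item[(b)] $|p^n-1|_{2\rho_n}\le R_n^{1/3}$ on $J_n^*$, and $|p^n-1|_{2\rho_n}\le e^{-\mu_n}$ at its outer endpoint.
\item[(c)] Across $J_n^*$, $r$ increases by at most $C/\mu_n$, and $\psi$ increases by an amount in $[\log^2\mu_n,\,4\log^2\mu_n]$. Also $\int_{J_n^*}\sqrt b\le\mu_n^{-1/3}$ and $L(J_n^*)\le C\mu_n\log\mu_n$.
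\item[(d)] On $J_n^*$ we have $\psi_r\le\mu_n^C$ and $|\partial_r^j\log\psi_r|\le C_j\mu_n^{C_j}$ for all $j$. Near the outer endpoint $b$ is constant, and $\frac12\mu_n^{-1000}\le b/r_z^2\le1$.
\end{enumerate}

Assume these for the earlier steps, and write $\mu=\mu_n$. By the symmetry $\sigma\mapsto-\sigma$ we may suppose that we extend to the right. By (c), $J_{n-1}$ has $1\le r\le\frac54$, $\int\sqrt b\le\frac34$ and $L\le\mu^{1/4}$. By (a), (b) and Cauchy's estimate,
\[|p^{n-1}-1|_{\rho_{n-1}}+|\partial_\theta p^{n-1}|_{\rho_{n-1}}\le\tfrac14\quad\text{on }J_{n-1}.\]
At the right endpoint, $|p^{n-1}-1|_{\rho_{n-1}}\le R_n^5$. For $n\ge3$ this holds because $e^{-\mu_{n-2}}+e^{-\mu_{n-1}^{1/3}}\le R_n^5$. For $n=1,2$ it follows from the bound on $p^0$ and (a).

The interval $J_n^*$ consists of a ramp followed by a chain. Let $r_0$ be the radius at the right endpoint of $J_{n-1}$, and let $\xi\in[\mu^{-1000},17]$ be the value of $b/r_z^2$ there. Put $r_1=r_0+1/\mu$. Take monotone cutoff functions $\chi_0,\chi_1$ on $[r_0,r_1]$, equal to $1$ near $r_0$ and $r_1$ respectively. Let them be supported in the first and last thirds, with $j$-th derivatives $O(\mu^j)$. Define the ramp by
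\[
\log\psi_r=\chi_0\log q_{\xi,r_0}+\chi_1\log q_{\delta,r_1}+(1-\chi_0-\chi_1)\log(3\mu\log^2\mu).
\]
This continues $b$ smoothly. Across the ramp, $\psi$ increases by an amount in $[\log^2\mu,\,3\log^2\mu]$. By (\ref{psir}) the ramp has $L\le C\log^2\mu$ and $\int\sqrt b\le2\mu^{-1/2}\log\mu$.

Lemma \ref{stab}, with $\tilde p=1$, extends $p^{n-1}$ across the ramp. Since $\rho_{n-1}/4\ge4/\sqrt\mu$, on the ramp we get
\[|p^{n-1}-1|_{4/\sqrt\mu}\le e^{C\log^2\mu}R_n^5\le R_n^{9/2}.\]
At $r_1$, rescale by $s=r_z$. By (c), $1\le s\le e^{5\log^2\mu}\le R_n^{-1/10}$. After rescaling, $\eta'(0)=-1$ and $b=\delta$ near the end of the ramp. So Proposition \ref{absorb} applies with $p^\circ=p^{n-1}|_{r=r_1}$, and its chain continues $b$ smoothly.

Let $p^n$ be the solution of Proposition \ref{absorb} on the chain. Continue it backwards across the ramp and $J_{n-1}$ by Lemma \ref{stab}, with $\tilde p=p^{n-1}$, $\rho=\rho_*$ and $\varepsilon=e^{-\mu^{2/5}}$. The change is at most
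\[e^{C\mu^{1/4}}e^{-\mu^{2/5}}\le e^{-\mu^{1/3}}\]
on the strip of width $\rho_*/4\ge2\rho_n$. This proves (a) and (b). Properties (c) and (d) follow from the definition of the ramp and from (\ref{chain}), since on the chain $\psi_r=b\eta^3/\eta'^2$ and $\partial_r=\eta^2|\eta'|^{-1}\partial_\tau$ in rescaled variables.

\medskip\noindent
{\it Step 2: the limit.} Let $A$ be the band over $\bigcup J_n$. At its two ends, $r$ tends to limits $r_\pm\le\frac32$. By (a) and Cauchy's estimates, $p^n$ converges with all $\theta$-derivatives to a solution $p$ of (\ref{riem}). On $J_n^*$ we have $|p-1|\le2R_n^{1/3}$ and $|\partial_\theta^jp|\le C_j$. Write (\ref{riem}) with $r$ as the variable, using (\ref{psir}). By (d), any given derivative of $p$ in $(r,\theta)$ is bounded on $J_n^*$ by a fixed power of $\mu_n$. On the other hand, by (c), on $J_n^*$
\begin{equation}\label{flat}
e^{-\psi}\le Ce^{-\log^2\mu_{n-2}}=O(\mu_n^{-j})\quad\text{for every }j .
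\end{equation}

Near either end the meridian is a graph with $|dz/dr|=e^{-\psi}$. By (d) and (\ref{flat}), all derivatives of $dz/dr$ tend to $0$ as $r\to r_\pm$. So the band extends by horizontal planes to a smooth surface of revolution $X^0$, with $K<0$ on $A$.

With $h=2/(p_++p_-)$, the second fundamental form defined by $p$ has
\[
l=c^{-1/2}h,\qquad w=\frac{\sqrt b}{2c}\,h\,(p_+-p_-),\qquad N=-\frac{b}{r^3c^{3/2}}\,h\,p_+p_- .
\]
By (\ref{psir}), each of the coefficients $c^{-1/2}$, $\sqrt b/c$ and $bc^{-3/2}$ is $e^{-\psi}$ times a function whose derivatives on $J_n^*$ are bounded by powers of $\mu_n$. Hence $\II$ vanishes to infinite order at $\partial A$. Extended by zero, it is a smooth solution of the Gauss--Codazzi equations on the whole surface. The same formulas show that $\sup|\II-\II^0|\to0$ as $\mu_0\to\infty$, where $\II^0$ is the second fundamental form of $X^0$.

\medskip\noindent
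{\it Step 3: the embedding.} Bonnet's theorem gives an isometric immersion $X$ of the universal cover with second fundamental form $\II$. On each planar end $\II=0$, so there $X=T_\pm X^0$ for proper rigid motions $T_\pm$. Normalize $T_-$ to be the identity.

Since $\II$ is $\pi$-periodic, $X(t,\theta+\pi)=TX(t,\theta)$ for one proper rigid motion $T$. The two ends give
\[T=\mathcal R_\pi=T_+\mathcal R_\pi T_+^{-1}.\]
So $X$ is $2\pi$-periodic, and $T_+$ preserves the $z$-axis. Integrating the frame equations along meridians shows that $X-X^0$ tends to $0$ in $C^1(\bar A)$ as $\mu_0\to\infty$. Thus $T_+$ is close to the identity. It is therefore a screw motion about the $z$-axis, which proves (1).

The band $X^0(\bar A)$ is a fixed piece of the hyperboloid, together with two collars whose meridians are monotone in $r$ and $z$ and have length $O(1/\mu_1)$. So $|X^0(x)-X^0(x')|\ge C^{-1}\mathrm{dist}(x,x')$ on $\bar A$, uniformly in $\mu_0$. For large $\mu_0$ it follows that $X$ is injective on $\bar A$. Since $K<0$ on $A$, no linear function has a local extremum on $X(A)$. So $X(A)$ lies strictly between the two planes, and $X$ is an embedding.

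Finally, by (a), the coefficient of $\cos2\theta$ in $y$ at $\sigma=0$ is
\[R_2^6+O\Big(\sum_{n\ge1}e^{-\mu_n^{1/3}}\Big)\ne0 .\]
This proves (2).
\end{proof}

\section{Isometric embeddings of closed surfaces}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $X$ be as in Theorem \ref{thm2}, and define $X_\alpha$ by (\ref{flex}). The metric is invariant under $\theta\mapsto\theta+\alpha$, so each $X_\alpha$ is an isometric embedding. By Theorem \ref{thm2}(1), $X_\alpha=X$ outside $A$. Since $K<0$ on $A$, the band $X_\alpha(A)$ lies in the convex hull of its two boundary circles. So it lies in the open slab between the two planes, and in the cylinder $\{r<2\}$.

For genus zero, take two convex bodies with smooth boundary, one above the slab and one below it. Let each contain the disc $\{r\le2\}$ of the adjacent plane. Remove the two discs bounded by $X(\partial A)$ from their boundaries, and insert $X_\alpha(\bar A)$. The result is a smooth embedded sphere.

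For genus $\gamma\ge1$, take a convex body with smooth boundary in the closed slab, containing $\gamma$ disjoint horizontal translates of the part of $\{r\le2\}$ in the closed slab. In the same way insert $X_\alpha(\bar A)$ in the first of these cylinders, and fixed copies of $X(\bar A)$ in the others. The result is a smooth embedded surface of genus $\gamma$. Its set $\{K>0\}$ is that of the convex body, so it is tight.

In both cases we obtain a smooth family $X_\alpha$ of isometric embeddings of one surface $(M,g)$, which agree outside $A$. Choose the convex bodies so that the set $\{K>0\}$ in $\R^3$ has no nontrivial symmetry. Then a congruence between $X_\alpha(M)$ and $X_{\alpha'}(M)$ must be the identity. So $X_\alpha^{-1}\circ X_{\alpha'}$ is an isometry of $(M,g)$ fixing an open set, and hence $X_\alpha=X_{\alpha'}$. By Theorem \ref{thm2}(2), $\alpha-\alpha'\in\pi\mathbb Z$.
\end{proof}

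The construction is local, so flexibility is not tied to any global shape.

\begin{coro}
Every smooth closed surface embedded in $\R^3$ can be made flexible by a smooth modification inside an arbitrarily small ball, without changing its topology.
\end{coro}

\begin{proof}
Make a small disc of the surface planar. Attach to it one end of a small scaled copy of $X(\bar A)$, and close the other end with a small convex body as above.
\end{proof}

Our surfaces are not analytic. Their curvature vanishes to infinite order on $\partial A$, and this is essential to the method. So Theorem \ref{thm1} does not decide whether Nirenberg's condition on closed asymptotic curves is needed when $\nabla K\ne0$ on $\{K=0\}$. It also leaves open the analytic form of Euler's conjecture.

\medskip\noindent
{\it Question: Is there a flexible real analytic closed surface in $\R^3$?}

\begin{thebibliography}{99}
\bibitem{AS} A. Agrachev and A. Sarychev, {\it Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005).
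\bibitem{A} A. D. Alexandrov, {\it On a class of closed surfaces}, Mat. Sbornik 4 (1938).
\bibitem{CV} S. Cohn-Vossen, {\it Unstarre geschlossene Fl\"achen}, Math. Ann. 102 (1930).
\bibitem{CP} M. Coiculescu and S. Palasek, {\it Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, preprint, 2025.
\bibitem{CJS} F. Colombini, E. Jannelli and S. Spagnolo, {\it Nonuniqueness in hyperbolic Cauchy problems}, Ann. of Math. 126 (1987).
\bibitem{Co} R. Connelly, {\it A counterexample to the rigidity conjecture for polyhedra}, Publ. Math. IH\'ES 47 (1977).
\bibitem{Gh} M. Ghomi, {\it Open problems in geometry of curves and surfaces}, problem list.
\bibitem{GL} P. Guan and Y. Y. Li, {\it The Weyl problem with nonnegative Gauss curvature}, J. Differential Geom. 39 (1994).
\bibitem{GLu} P. Guan and S. Lu, {\it Curvature estimates for immersed hypersurfaces in Riemannian manifolds}, Invent. Math. 208 (2017).
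\bibitem{HK} Q. Han and M. Khuri, {\it Rigidity in the class of orientable compact surfaces of minimal total absolute curvature}, Differential Geom. Appl. 29 (2011).
\bibitem{HZ} J. Hong and C. Zuily, {\it Isometric embedding of the 2-sphere with nonnegative curvature in $\R^3$}, Math. Z. 219 (1995).
\bibitem{Ku} N. Kuiper, {\it On $C^1$-isometric imbeddings I, II}, Indag. Math. 17 (1955).
\bibitem{LW} C. Li and Z. Wang, {\it The Weyl problem in warped product space}, arXiv:1603.01350.
\bibitem{Lu} S. Lu, {\it On Weyl's embedding problem in Riemannian manifolds}, arXiv:1608.07539.
\bibitem{N1} L. Nirenberg, {\it The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. 6 (1953).
\bibitem{N2} L. Nirenberg, {\it Rigidity of a class of closed surfaces}, in Nonlinear Problems, Univ. of Wisconsin Press, 1963.
\bibitem{Pl} A. Pli\'s, {\it The problem of uniqueness for the solution of a system of partial differential equations}, Bull. Acad. Polon. Sci. 2 (1954).
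\bibitem{P} A. V. Pogorelov, {\it Extrinsic geometry of convex surfaces}, Amer. Math. Soc., 1973.
\bibitem{T} D. A. Trotsenko, {\it Nonrigid analytic surfaces of revolution}, Siberian Math. J. 21 (1980).
\bibitem{Y} S.-T. Yau, {\it Open problems in geometry}, Proc. Sympos. Pure Math. 54, Part 1, 1993.
\end{thebibliography}

\end{document}
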